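# Exceptional bases on projective spaces: Markov descent and infinitely many braid orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lattice form of the Bondal–Polishchuk conjecture predicts that mutations, sign changes and isometries act transitively on the exceptional bases of $K_0(\mathbb P^n)$. It holds for $n\le 3$. We prove that for every $n\geq 4$ there are infinitely many orbits. This remains true among the bases which are congruent to the Beilinson basis modulo a given integer, and all of whose mutations have positive ranks and positive Euler pairings.

The proof rests on a version of Markov's descent in arbitrary rank. We introduce convex helices, and show that the braid group acts freely on their bases and that every orbit contains only finitely many reduced helices. In particular, for all $n\ge2$, every mutation of the Beilinson helix returns to it by moves which lower the rank, and each bundle in such a helix is determined, among all these bundles, by its slope.

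## 1. Introduction

Dimitrov and Katzarkov [DK1], [DK2] call an embedded copy of the derived category of the $(l+1)$-Kronecker quiver a *non-commutative curve of genus $l$*. They count these curves in $D^b(\mathbb P^2)$, and the answer is governed by the Markov equation. Two classical facts lie behind this answer: the exceptional bases of $K_0(\mathbb P^2)$ admit a descent, and the descent always ends at a triple of line bundles. In this paper we determine what becomes of these two facts for $\mathbb P^n$.

A basis $(e_1,\dots,e_N)$ of a lattice with a bilinear form $\chi$ is *exceptional* if its Gram matrix $S=(\chi(e_i,e_j))$ is upper triangular with units on the diagonal. The braid group $B_N$ acts on such bases by mutations. We call two bases *equivalent* if they are related by mutations, changes of signs and isometries of the lattice. The lattice form of the transitivity conjecture of Bondal and Polishchuk [BP] (see Gorodentsev [Go] and the survey [GK]) is:

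$$\textit{every exceptional basis of } K_0(\mathbb P^n) \textit{ is equivalent to } (\mathcal O,\mathcal O(1),\dots,\mathcal O(n)). \tag{1}$$

To the best of our knowledge, (1) was open for every $n\geq4$. Our main result is:

**Theorem 1.1.** *For each $n\geq 4$ the lattice $K_0(\mathbb P^n)$ has infinitely many pairwise inequivalent exceptional bases. For any $m\geq1$ they can be chosen convex and congruent to $(\mathcal O,\dots,\mathcal O(n))$ modulo $m$.*

A basis is *convex* if all maximal minors of its helix are positive (Definition 3.1). Every mutation of the bases which we construct has positive ranks, increasing slopes and positive entries above the diagonal of $S$. So neither these inequalities nor congruences modulo a fixed integer repair (1). In terms of Gram matrices, the higher Markov equation
$$\det\big(\lambda S^T-(-1)^nS\big)=(\lambda-1)^{n+1}$$
has infinitely many braid orbits of positive integer solutions. The complete picture is:

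| | $n=2$ | $n=3$ | $n\geq 4$ |
|---|---|---|---|
| equivalence classes in $K_0(\mathbb P^n)$ | one (Markov, Rudakov [Ru]) | one (Nogin [No]) | infinitely many |

The phenomenon is not special to projective spaces.

**Theorem 1.2.** *If a lattice of rank $N\geq5$ has a convex exceptional basis, then it has infinitely many pairwise inequivalent ones.*

Descent, on the other hand, survives in every rank. A *move* carries one member of a helix through several of its successors and keeps the other members. For $\mathbb P^2$ it is a Vieta involution. We measure a vector by a *height*. In any lattice one can take $\chi(e,\kappa e)$, where $\kappa$ is the inverse Serre operator up to sign, and in $K_0(\mathbb P^n)$ one can also take the absolute value of the rank. A helix is *reduced* if no move lowers the height.

**Theorem 1.3.** *Let $\Omega$ be the braid orbit of a convex exceptional basis in a lattice of rank $N\geq3$. Then $B_N$ acts freely on $\Omega$. The orbit contains finitely many reduced helices, and any two of them are joined by moves which preserve the height. Every maximal sequence of moves lowering the height ends at one of them.*

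Section 8 gives consequences for exceptional bundles and non-commutative curves on $\mathbb P^n$. We do not decide the categorical conjecture, which concerns full exceptional collections in $D^b(\mathbb P^n)$. Theorem 1.1 shows that for $n\ge 4$ it cannot be proved by establishing (1) first.

**1.1.** We recall the closest earlier work. On $\mathbb P^3$, Nogin's theorem was lifted to collections of bundles by Polishchuk [Pol]. Freeness and transitivity for all full collections on $\mathbb P^3$ are due to Nordskova and Van den Bergh [NV]. Categorical transitivity fails for some other categories [CHS], and the lattice problem for surfaces is studied in [Kr].

Fan and Whang [FW] proved that in rank four the integer matrices $S$, for which $S^{-T}S$ has a given characteristic polynomial with non-zero discriminant, form finitely many orbits. Example 7.3 shows that this is false in rank five.

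**1.2.** We describe the proofs and the origin of the tools. Section 3 shows that convexity is preserved by mutations and by real deformations. On sequences of vectors, a mutation is the operation studied by Fraser for Grassmannians [Fr], and our argument for it is the removal of a bridge, familiar from the theory of the positive Grassmannian [Pos]. Positive coordinates on spaces of matrices $S$ appear in [CS]. Section 4 derives freeness from Dehornoy's theorem on braid words.

Section 5 proves one inequality between the heights of four vectors. In Section 6 this inequality gives the local confluence needed for Newman's lemma, and hence the descent.

In Section 7 we find an isometry of $\langle e_1,\dots,e_4\rangle$ which is independent of the Serre operator of this sublattice. We apply its powers to the first four vectors and keep the remaining ones. This is an analogue of bending [JM]; bending by algebraic units is used in the construction of thin groups, for example in [BL]. Two applications of the descent, in ranks $N$ and $4$, separate the resulting orbits.

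## 2. Notations

A *lattice* is a free abelian group $\Lambda$ of rank $N\geq3$ with an integer bilinear form $\chi$ which admits an exceptional basis. We put $V=\Lambda\otimes\mathbb R$. In Sections 3 and 4 the exceptional bases may be real bases of $V$.

Put $R_ba=\chi(a,b)b-a$. The generator $\sigma_i\in B_N$ and its inverse act on the pair $(a,b)=(e_i,e_{i+1})$ by
$$\sigma_i:(a,b)\mapsto(b,R_ba),\qquad \sigma_i^{-1}:(a,b)\mapsto(\chi(a,b)a-b,\ a).$$
Mutations preserve $e_1\wedge\dots\wedge e_N$, commute with isometries, and normalize the group of sign changes. We note that $\chi(b,R_ba)=\chi(a,b)$.

The operator $\kappa$ is defined by
$$\chi(\kappa a,b)=(-1)^{N-1}\chi(b,a).$$
It is an isometry of $\Lambda$ and commutes with all isometries. Pairing with $e_1,\dots,e_N$ shows that $\kappa e_1=R_{e_N}\cdots R_{e_2}e_1$. For $K_0(\mathbb P^n)$ we have $N=n+1$ and $\kappa=\otimes\,\mathcal O(n+1)$.

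The *helix* of a basis is the sequence $(e_i)_{i\in\mathbb Z}$ with $e_{i+N}=\kappa e_i$, considered up to a shift of the index. Any $N$ consecutive terms form an exceptional basis in the same braid orbit. In particular $\kappa$ preserves every braid orbit. A mutation at $i$ changes the helix at all positions congruent to $i,i+1$ modulo $N$. The *helices of an orbit* are the helices of its bases.

Reversing the order and transposing $\chi$ interchanges left and right mutations and replaces $\kappa$ by $\kappa^{-1}$. We call this operation *reversal*.

We normalize the determinant by $\det(e_1,\dots,e_N)=1$. For a finite set $I\subset\mathbb Z$ we write $e_I$ for the corresponding vectors in increasing order of indices, and $[I]=\det(e_I)$ if $|I|=N$. For $|K|=N-2$ and cyclically ordered $a,b,c,d\notin K$ we have the Plücker relation
$$[Kac][Kbd]=[Kab][Kcd]+[Kad][Kbc]. \tag{2}$$

Besides Dirichlet's unit theorem, the proofs of the main theorems use the following three results.

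* **Fekete's lemma** [Pi, Chapter 2]. Let $\varphi_1,\dots,\varphi_k$ be linear forms and $(v_i)$ a sequence of vectors. If for each $s\le k$ the form $\varphi_1\wedge\dots\wedge\varphi_s$ is positive on any $s$ consecutive terms, then $\varphi_1\wedge\dots\wedge\varphi_k$ is positive on every increasing $k$-tuple of terms.
* **Dehornoy's theorem** [De]. Every non-trivial braid is represented by a word in which the generator of highest index occurs only with positive exponents or only with negative exponents.
* **Newman's lemma** [Ne]. Consider a connected directed graph without infinite directed paths. Suppose that any two edges with a common source extend to directed paths with a common end. Then the graph has exactly one sink, and every maximal directed path ends there.

## 3. Convex helices

**Definition 3.1.** A helix is *convex* if $[I]>0$ for every $N$-element set $I\subset\mathbb Z$. An exceptional basis is convex if its helix is.

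The helix $(\mathcal O(i))_{i\in\mathbb Z}$ is convex, because in the coordinates $\mathrm{ch}_0,\dots,\mathrm{ch}_n$ its minors are positive multiples of Vandermonde determinants. Convexity is preserved by isometries and by reversal.

In any helix, evaluation on $N$ consecutive terms gives
$$\chi(v,e_j)=\det(v,e_{j+1},\dots,e_{j+N-1}),\qquad \chi(e_j,v)=\det(e_{j-N+1},\dots,e_{j-1},v). \tag{3}$$

**Remark 3.2.** For a convex helix the following hold.

(a) Any $N$ terms are linearly independent. In particular, each term is a cyclic vector for $\kappa$, so an isometry is determined by its value on one term.

(b) By (3), $\chi(e_i,e_j)>0$ for $i\le j$, and $\chi(e_i,e_j)=0$ exactly when $0<i-j<N$.

(c) The set of terms determines the helix. Indeed, (b) recovers the set $\{e_{j+1},\dots,e_{j+N-1}\}$ from $e_j$, and then recovers the order on this set.

### 3.1. Ratios of minors

Let $(e_i)$ be any sequence in $V$ with all $[I]>0$. For $J\subset\mathbb Z\setminus\{i,i+1\}$ with $|J|=N-1$ put
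$$\tau_i(J)=\frac{[J\cup\{i+1\}]}{[J\cup\{i\}]}.$$
This equals $\varphi(e_{i+1})/\varphi(e_i)$ for any non-zero linear form $\varphi$ vanishing on $e_J$. We order $\mathbb Z\setminus\{i,i+1\}$ as follows: first $i+2,i+3,\dots$, and after all of these $\dots,i-2,i-1$.

**Lemma 3.3.** *If $J\neq J'$ and $J\le J'$ term by term in this order, then $\tau_i(J)<\tau_i(J')$. In particular $\tau_i$ is minimal at $\{i+2,\dots,i+N\}$ and maximal at $\{i-N+1,\dots,i-1\}$.*

*Proof.* If $j$ precedes $j'$, then $i,i+1,j,j'$ are cyclically ordered, and (2) gives
$$[K,i,j]\,[K,i+1,j']>[K,i,j']\,[K,i+1,j].$$
Thus $\tau_i(Kj)<\tau_i(Kj')$. We pass from $J$ to $J'$ by such replacements, starting from the last element. $\square$

**Lemma 3.4.** *A helix with all $[I]\ge0$ is convex.*

*Proof.* Suppose that $[I]=0$, and choose such an $I$ with $\max I-\min I$ minimal. Write $I=K\cup\{a,c\}$, where $a=\min I$ and $c=\max I$. Consecutive minors equal $1$, so there is $b\notin I$ with $a<b<c$. By minimality $[Kab]>0$ and $[Kbc]>0$.

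Now (2) gives $[Kcd]=0$ for every $d>c$. The vectors $e_K,e_c$ are independent, so all $e_d$ with $d>c$ lie in one hyperplane. This is impossible in a helix. $\square$

**Proposition 3.5.** *A mutation of a convex helix is convex.*

*Proof.* By reversal it is enough to treat the right mutation at $i$. Put $x=\chi(e_i,e_{i+1})>0$. By (3) and Lemma 3.3, the minimum of $\tau_i$ is $1/x$. Hence, for $0<t<1/x$, replacing $e_{i+1}$ by $e_{i+1}-te_i$ keeps all minors positive.

For another index $j\equiv i \pmod N$, this replacement does not affect $e_j,\dots,e_{j+N}$. So the minimum of $\tau_j$ is still $1/x$, and we can repeat the operation at $j$. Each minor involves finitely many terms, so we can perform it at all $j\equiv i$. Letting $t\to1/x$ and rescaling, we see that the sequence in which every $e_{j+1}$ is replaced by $f_j=xe_{j+1}-e_j$ has non-negative minors.

In this sequence replace every $e_j$, $j\equiv i$, by $(e_j+f_j)/x=e_{j+1}$. This is a positive combination of two adjacent terms, so the minors stay non-negative. The result is the mutated helix, and Lemma 3.4 applies. $\square$

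### 3.2. The flag at infinity

**Proposition 3.6.** *Let $\Omega$ be the braid orbit of a convex basis. There are linear forms $\varphi_1,\dots,\varphi_N$ such that $D_k=\varphi_1\wedge\dots\wedge\varphi_k$ has the following properties.*

*(a) $D_k$ is positive on every increasing $k$-tuple in every helix of $\Omega$.*

*(b) $D_k\circ\kappa=c_kD_k$ with $c_k>0$.*

*In particular all eigenvalues of $\kappa$ are positive real numbers.*

*Proof.* Fix one helix of $\Omega$ and put $D_N=\det$. For $k<N$ and a set $J$ of $N-k$ large integers, consider the $k$-form $\det(\,\cdot\,,e_J)$, rescaled to take the value $1$ on $(e_1,\dots,e_k)$.

Let $I'$ be obtained from a $k$-element set $I$ by replacing $i\in I$ with $i+1\notin I$. The ratio of the values of our form on $e_{I'}$ and $e_I$ is $\tau_i((I\setminus\{i\})\cup J)$. By Lemma 3.3 it is increasing in $J$ and bounded above, so it has a finite positive limit as $\min J\to+\infty$. Any two $k$-element sets are joined by such replacements and their inverses. Hence the forms converge to a form $D_k$ which is positive on every $e_I$.

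The form $D_k$ is decomposable, with kernel $\lim_{m\to\infty}\operatorname{span}(e_m,\dots,e_{m+N-k-1})$. These kernels are nested and $\kappa$-invariant. This gives the forms $\varphi_k$ and constants $c_k$, and $c_k=D_k(\kappa e_I)/D_k(e_I)>0$. The eigenvalues of $\kappa$ are $c_k/c_{k-1}$, where $c_0=1$.

A helix and its mutation share a subsequence $(\kappa^me)_{m\in\mathbb Z}$. Taking $J$ in this subsequence, we see that their limit forms are proportional. Taking $I$ in it, we see that the factor is positive. So (a) holds on the whole orbit. $\square$

We call $\mu=\varphi_2/\varphi_1$ the *slope*. By (a) it strictly increases along every helix of $\Omega$. On $K_0(\mathbb P^n)$ the operator $\kappa$ has a single Jordan block, hence a unique invariant flag. In this case $\varphi_1$ is a multiple of the rank $r$, and $\mu$ is a non-constant affine function of the usual slope $\deg/r$.

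**Corollary 3.7.** *(a) The convex bases form an open and closed subset in the space of exceptional bases of $V$.*

*(b) If $(e_1,\dots,e_N)$ is convex and $3\le k\le N$, then $(e_1,\dots,e_k)$ is a convex basis of its span.*

*Proof.* (a) Closedness follows from Lemma 3.4. Let $D_k$ be the forms attached to a convex basis. For a nearby exceptional basis we have $D_k(e'_i,\dots,e'_{i+k-1})>0$ for $1\le i,k\le N$. By Proposition 3.6 (b) this holds for all $i\in\mathbb Z$, and Fekete's lemma gives convexity.

(b) Any $k$ consecutive terms of the helix of $(e_1,\dots,e_k)$, followed by $e_{k+1},\dots,e_N$, form a basis in the orbit of $(e_1,\dots,e_N)$. So for $s\le k$ the form $D_s$ is positive on any $s$ consecutive terms of the smaller helix. We apply Fekete's lemma again. $\square$

## 4. The action of $B_N$ is free

We identify $B_k$ with $\langle\sigma_1,\dots,\sigma_{k-1}\rangle\subset B_N$.

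**Proposition 4.1.** *Let $\mathbf e$ be a convex basis, $\beta\in B_N$ and $1\le k<N$. If the vectors of $\mathbf e$ and $\beta\mathbf e$ have equal slopes in each of the positions $k+1,\dots,N$, then $\beta\in B_k$. In particular $B_N$ acts freely on the orbit of $\mathbf e$.*

*Proof.* Assume $\beta\ne1$. Choose a word as in Dehornoy's theorem, and let $\sigma_l$ be its highest generator. The generators of lower index do not change position $l+1$.

The letter $\sigma_l$ replaces $(a,b)$ by $(b,R_ba)$. All intermediate bases are convex, so $\mu(R_ba)>\mu(b)$, and the slope in position $l+1$ increases. The letter $\sigma_l^{-1}$ puts $a$ in place of $b$, and this slope decreases. Only one of the two letters occurs. Hence the slope in position $l+1$ changes, and $l+1\le k$. $\square$

## 5. The inequality $\rho(a)\rho(R_gb)<\rho(b)\rho(R_ga)$

From now on $\Omega$ is the braid orbit of a convex basis of the lattice $\Lambda$.

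**Definition 5.1.** A *height* on $\Omega$ is a $\kappa$-invariant function $\rho$, with positive integer values, on the vectors of the helices of $\Omega$, such that
$$\rho(a)\,\rho(R_gb)<\rho(b)\,\rho(R_ga) \tag{4}$$
for any three consecutive terms $a,b,g$ of any of these helices.

**Proposition 5.2.** *The function $q(e)=\chi(e,\kappa e)$ is a height. If $\Lambda=K_0(\mathbb P^n)$, then $|r|$ is a height as well. Both functions are invariant under isometries of $\Lambda$.*

*Proof.* Positivity follows from Remark 3.2 (b) and Proposition 3.6. An isometry commutes with $\kappa$, so it preserves $q$. On $K_0(\mathbb P^n)$ it also preserves the line spanned by $r$, and therefore sends $r$ to $\pm r$.

Let $(a,b,g)=(e_i,e_{i+1},e_{i+2})$. By (3),
$$t:=\frac{\chi(b,g)}{\chi(a,g)}=\tau_i(\{i+3,\dots,i+N+1\}).$$
The forms $\chi(\cdot,\kappa b)$ and $\chi(\kappa^{-1}a,\cdot)$ vanish on the terms indexed by $\{i+N+2,\dots,i+2N\}$ and $\{i-2N+1,\dots,i-N-1\}$, respectively. Both sets come later in the order of Lemma 3.3. Therefore
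$$\frac{q(b)}{q(a)}=\frac{\chi(b,\kappa b)}{\chi(a,\kappa b)}\cdot\frac{\chi(\kappa^{-1}a,b)}{\chi(\kappa^{-1}a,a)}>t^2. \tag{5}$$
On $K_0(\mathbb P^n)$ the construction of $\varphi_1$ and Lemma 3.3 give
$$\frac{r(b)}{r(a)}=\lim_{m\to\infty}\tau_i(\{m,\dots,m+N-2\})>t. \tag{6}$$

Put $a'=R_ga$ and $b'=R_gb$. Then $g,a',b'$ are consecutive in a helix of $\Omega$, and $\chi(g,a')/\chi(g,b')=1/t$. Applying (5) and (6) to the reversal of this helix, we get $q(a')/q(b')>t^{-2}$ and $r(a')/r(b')>t^{-1}$. Multiplying by (5) and (6), respectively, we obtain (4). $\square$

## 6. Markov descent

A *vertex* of a helix is a $\kappa$-orbit of its terms. A convex helix has $N$ distinct vertices, and they determine it by Remark 3.2 (c).

**Definition 6.1.** A *move* of the vertex of $e_i$ mutates $e_i$ to the right through $e_{i+1},\dots,e_{i+s}$, periodically, where $1\le s\le N-2$. A helix is *reduced* for a height $\rho$ if no move replaces a vertex by one of smaller height.

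Taking $s=N-1$ would return the original helix. So the $N-1$ helices with $s=0,\dots,N-2$ are obtained from each other by moves, and the inverse of a move is a move. Since mutations are moves, any two helices of $\Omega$ are joined by moves.

Fix a height $\rho$. A well-ordering $\prec$ of the vertices of all helices of $\Omega$ is *admissible* if $\rho(v)<\rho(v')$ implies $v\prec v'$. To give one is the same as to well-order each level set of $\rho$. A move is *$\prec$-decreasing* if it replaces a vertex by an earlier one. There is no infinite sequence of such moves.

**Lemma 6.2.** *For an admissible order, any two $\prec$-decreasing moves from a helix $C$ extend to sequences of $\prec$-decreasing moves with a common end.*

*Proof.* If both moves change the same vertex, their results are equal or differ by a move, which is $\prec$-decreasing in one direction. So assume that they change different vertices.

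Put $p=N-2$. Enumerate the terms of the other $p$ vertices in their order as $(g_j)_{j\in\mathbb Z}$, so that $g_{j+p}=\kappa g_j$. Bringing the two distinguished vertices together, we get a basis $(a_0,b_0,g_1,\dots,g_p)$ in $\Omega$. Define
$$a_j=R_{g_j}a_{j-1},\qquad b_j=R_{g_j}b_{j-1}\qquad(j\in\mathbb Z),$$
using left mutations for negative $j$. For $j\le k\le j+p$ let $C(j,k)$ be the helix of
$$(a_j,\ g_{j+1},\dots,g_k,\ b_k,\ g_{k+1},\dots,g_{j+p}).$$
These are helices of $\Omega$, and $C$ is one of them. The moves of $a_j$ in $C(j,k)$ give the helices $C(i,k)$ with $k-p\le i\le k$. The moves of $b_k$ give the helices $C(j,i)$ with $j\le i\le j+p$. It is enough to show that in this family only one helix admits no $\prec$-decreasing move of these two kinds.

Put $\alpha_i=\log\rho(a_i)$ and $\beta_i=\log\rho(b_i)$. We apply (4) to the terms $a_i,b_i,g_{i+1}$ of $C(i,i)$ and to the terms $b_{i+p},\kappa a_i,\kappa g_{i+1}$ of $C(i,i+p)$. This gives
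$$\beta_{i+1}-\beta_i<\alpha_{i+1}-\alpha_i<\beta_{i+p+1}-\beta_{i+p}.$$
Summing, we obtain
$$\beta_{i'}-\beta_i<\alpha_{i'}-\alpha_i<\beta_{i'+p}-\beta_{i+p}\qquad(i<i'). \tag{7}$$

Suppose that $C(j,k)$ admits no $\prec$-decreasing move of the two kinds. Then $\alpha_i\ge\alpha_j$ for $i\in[k-p,k]$ and $\beta_i\ge\beta_k$ for $i\in[j,j+p]$. We claim that
$$\alpha_i>\alpha_j\ \text{ for } i\notin[k-p,k],\qquad \beta_i>\beta_k\ \text{ for } i\notin[j,j+p]. \tag{8}$$

For $i\geq j$ we use increasing induction, treating $\beta_i$ before $\alpha_i$.

* If $i>j+p$, then (7) gives $\beta_i-\beta_{j+p}>\alpha_{i-p}-\alpha_j\ge0$. Hence $\beta_i>\beta_{j+p}\ge\beta_k$.
* If $i>k$, then (7) gives $\alpha_i-\alpha_k>\beta_i-\beta_k\ge0$. Hence $\alpha_i>\alpha_k\ge\alpha_j$.

For $i\le k$ we use decreasing induction, treating $\alpha_i$ before $\beta_i$.

* If $i<k-p$, then $\alpha_{k-p}-\alpha_i<\beta_k-\beta_{i+p}\le0$. Hence $\alpha_i>\alpha_{k-p}\ge\alpha_j$.
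* If $i<j$, then $\beta_j-\beta_i<\alpha_j-\alpha_i\le0$. Hence $\beta_i>\beta_j\ge\beta_k$.

This proves (8). It follows that the vertex of $a_j$ is the $\prec$-least among the vertices of all $a_i$, and the vertex of $b_k$ is the $\prec$-least among those of all $b_i$. So the vertices of $C(j,k)$ are determined, and with them the helix. $\square$

By Newman's lemma, each admissible order has exactly one helix without $\prec$-decreasing moves. We call it the *sink*. Every helix of $\Omega$ reaches it by $\prec$-decreasing moves.

**Theorem 6.3.** *Let $\rho$ be a height on $\Omega$.*

*(a) Any two reduced helices are joined by at most $2N^2$ moves, each of which preserves the height.*

*(b) There are finitely many reduced helices, and every maximal sequence of moves lowering the height ends at one of them.*

*(c) For each $X$, only finitely many helices of $\Omega$ have all heights at most $X$.*

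*Proof.* Let $C,C'$ be reduced. Choose an admissible order in which each level set of $\rho$ begins with the vertices of $C'$, continues with the remaining vertices of $C$, and ends with all other vertices.

Then $C'$ is the sink. Indeed, a $\prec$-decreasing move from $C'$ cannot lower the height. So it would replace a vertex by another vertex of $C'$, whereas the vertices of a helix are distinct.

Thus $C$ reaches $C'$ by $\prec$-decreasing moves, and the sum of the heights of the vertices of $C'$ is at most that of $C$. By symmetry the two sums are equal. Hence all these moves preserve the height. By the choice of the order, they involve only vertices of $C$ and $C'$. Each of the $N$ vertices can therefore be replaced fewer than $2N$ times. This proves (a).

A helix admits finitely many moves and heights are positive integers, so (b) follows. A helix as in (c) is within $NX$ moves of a reduced one, which proves (c). $\square$

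Theorem 1.3 follows from Propositions 4.1 and 5.2 and Theorem 6.3.

## 7. Infinitely many orbits

### 7.1. Isometries in rank four

**Lemma 7.1.** *Let $L$ be a lattice of rank four with a convex basis, and let $\kappa_L$ be its operator $\kappa$. There is a continuous one-parameter group $(u^s)_{s\in\mathbb R}$ of isometries of $L\otimes\mathbb R$ such that $u=u^1$ is an automorphism of $L$, and $u^a=\kappa_L^b$ with $a,b\in\mathbb Z$ implies $a=0$.*

*Proof.* The operator $\kappa_L$ has a cyclic vector and positive eigenvalues. So the algebra $A=\mathbb Q[\kappa_L]$ has dimension four. Taking adjoints with respect to $\chi$ gives the involution $x\mapsto\bar x$ of $A$ with $\bar\kappa_L=\kappa_L^{-1}$. It preserves the order $\mathbb Z[\kappa_L]$. If $w\in A\otimes\mathbb R$ and $\bar w=-w$, then all $\exp(sw)$ are isometries.

*Suppose that $\kappa_L$ is not semisimple.* Let $w_0\in A$ be the logarithm of its unipotent part. It is non-zero and nilpotent, and $\bar w_0=-w_0$. If $\kappa_L$ is not unipotent, put $w=w_0$. If $\kappa_L$ is unipotent, it has a single Jordan block, and we put $w=w_0^3$; then $w$ and $w_0$ are linearly independent. For a suitable positive integer $d$ the operators $\exp(\pm dw)$ preserve $L$. Put $u^s=\exp(sdw)$. The last assertion follows by comparing eigenvalues in the first case and logarithms in the second.

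*Suppose that $\kappa_L$ is semisimple.* Its four eigenvalues are distinct and positive, and they form a set closed under inversion. So none of them is $1$, and, being algebraic units, they are irrational. There are two possibilities.

* $A$ is a totally real quartic field, and the involution fixes a real quadratic field.
* $A$ is a product of two real quadratic fields. Each quadratic factor of the characteristic polynomial has constant term $1$, so the involution preserves both fields and fixes $\mathbb Q\times\mathbb Q$.

By Dirichlet's theorem, the kernel of $x\mapsto x\bar x$ on $\mathbb Z[\kappa_L]^\times$ has rank at least $3-1=2$ in the first case and $2-0=2$ in the second. Choose $x$ in this kernel multiplicatively independent of $\kappa_L$. Then $u=x^2$ is diagonalizable with positive eigenvalues, and we put $u^s=\exp(s\log u)$. $\square$

### 7.2. Proof of Theorems 1.1 and 1.2

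First we note that two equivalent convex bases differ by a braid and an isometry. Indeed, after applying a braid and an isometry they differ by signs. By Remark 3.2 (b) all these signs are equal, and $-1$ is an isometry.

For Theorem 1.2 take $\rho=q$. Choose a convex basis $\mathbf e=(e_1,\dots,e_N)$ of $\Lambda$ such that $\rho(e_N)$ is minimal among all vectors of all convex bases of $\Lambda$. This is possible because any term of a helix is the last vector of one of its bases. For Theorem 1.1 take $\rho=|r|$ and $\mathbf e=(\mathcal O,\dots,\mathcal O(n))$, which has the same minimality property.

Let $L=\langle e_1,\dots,e_4\rangle$. By Corollary 3.7 (b) we can apply Lemma 7.1 to $L$. Put
$$\mathbf e(s)=(u^se_1,\ u^se_2,\ u^se_3,\ u^se_4,\ e_5,\dots,e_N),\qquad s\in\mathbb R.$$
These are exceptional bases of $V$, since $u^s$ is an isometry and $\chi(e_j,L)=0$ for $j>4$. By Corollary 3.7 (a) they are all convex. For $s\in\mathbb Z$ they are bases of $\Lambda$. We will show that
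$$\textit{each equivalence class contains } \mathbf e(s) \textit{ for only finitely many } s\in\mathbb Z. \tag{9}$$

Suppose not. Then for infinitely many $s$ there are isometries $\gamma_s$ of $\Lambda$ such that all $\gamma_s\mathbf e(s)$ lie in one braid orbit $\Omega$.

*Step 1: removing the isometries.* Starting from the helix of $\mathbf e(s)$, apply moves which lower $\rho$ until a reduced helix $C_s$ is reached. The vertex of $e_N$ is never moved, because its height is minimal. So $C_s$ contains $e_N$.

The helices $\gamma_sC_s$ are reduced helices of $\Omega$. By Theorem 6.3 they have finitely many vertices altogether. Hence $\gamma_se_N=\kappa^j\gamma_{s'}e_N$ for some $s\ne s'$ and $j\in\mathbb Z$. Remark 3.2 (a) gives $\gamma_s=\kappa^j\gamma_{s'}$. Since $\kappa$ preserves braid orbits, $\mathbf e(s)=\beta\,\mathbf e(s')$ for some $\beta\in B_N$.

*Step 2: passing to rank four.* The two bases agree in positions $5,\dots,N$, so $\beta\in B_4$ by Proposition 4.1. Therefore the isometry $v=u^{s-s'}$ of $L$ preserves the $B_4$-orbit of the convex basis $(u^{s'}e_1,\dots,u^{s'}e_4)$.

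It also preserves the height $\chi(f,\kappa_Lf)$ on this orbit. By Theorem 6.3, applied to $L$, it permutes the finitely many vertices of the reduced helices. So $v^af=\kappa_L^bf$ for a term $f$ of such a helix and some $a>0$, $b\in\mathbb Z$. By Remark 3.2 (a), $u^{a(s-s')}=\kappa_L^b$. This contradicts Lemma 7.1.

We have proved (9), and with it Theorem 1.2. For Theorem 1.1, let $s$ run over the multiples of the order of $u$ in $\mathrm{GL}(L/mL)$. $\square$

The helices in Theorem 1.1 contain $\mathcal O(n)$ and $\mathcal O(2n+1)$, in this order. So Proposition 3.6 shows that all their mutations have positive ranks and increasing slopes $\deg/r$, as claimed in the introduction.

### 7.3. Two examples

**Example 7.2.** In $K_0(\mathbb P^4)$ let $e_5=\mathcal O(4)$, and let $e_1,\dots,e_4$ be the columns of the matrix $U$ below, written in the basis $\mathcal O,\dots,\mathcal O(3)$. Matrix multiplication shows that their Gram matrix is $S$:
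$$U=\begin{pmatrix}-42&-56&-45&-24\\126&168&136&75\\-105&-141&-117&-71\\29&40&36&28\end{pmatrix},\qquad S=\begin{pmatrix}1&5&15&35&40\\0&1&5&15&45\\0&0&1&5&35\\0&0&0&1&20\\0&0&0&0&1\end{pmatrix}.$$
So they form an exceptional basis. The ranks before and after the moves are:

| | $e_1$ | $e_2$ | $e_3$ | $e_4$ | $e_5$ |
|---|---|---|---|---|---|
| rank | 8 | 11 | 10 | 8 | 1 |
| after a move, $s=1,2,3$ | 47, 53, 27 | 39, 41, 29 | 30, 35, 45 | 12, 68, 42 | 279, 491, 159 |

The helix is reduced. If the basis were equivalent to the Beilinson basis, Theorem 6.3 (a) would force all five ranks to be $1$. Hence it is an explicit counterexample to (1).

**Example 7.3.** By Corollary 3.7 (b), Theorem 1.2 applies to $\langle\mathcal O,\dots,\mathcal O(4)\rangle\subset K_0(\mathbb P^5)$. The operator $\kappa=S^{-T}S$ of this lattice has the characteristic polynomial
$$(\lambda-1)(\lambda^4-455\lambda^3+2976\lambda^2-455\lambda+1),$$
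whose roots are distinct. So the finiteness theorem of [FW] does not extend to rank five.

## 8. Exceptional bundles and non-commutative curves on $\mathbb P^n$

In this section the ground field is $\mathbb C$ and $n\ge2$. A full exceptional collection in $D^b(\mathbb P^n)$ is *constructible* if it is obtained from $(\mathcal O,\dots,\mathcal O(n))$ by mutations and shifts. After suitable shifts it is a strong exceptional collection of vector bundles [BP], and we normalize it in this way. Its members and its helix are also called constructible. Since ranks are positive, mutations of these collections induce on classes exactly the mutations of Section 2.

**Corollary 8.1.** *(a) $B_{n+1}$ acts freely on the constructible collections.*

*(b) Every constructible helix other than $(\mathcal O(i))_{i\in\mathbb Z}$ admits a move lowering the rank. Any maximal sequence of such moves ends at $(\mathcal O(i))_{i\in\mathbb Z}$.*

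*(c) Two constructible bundles with the same slope are isomorphic. The constructible bundles are in bijection with the cosets of $B_n$ in $B_{n+1}$.*

*Proof.* (a) follows from Proposition 4.1.

(b) A move replaces $\mathcal O(i)$ by $\Lambda^sT_{\mathbb P^n}(i)$ with $1\le s\le n-1$, which has rank $\binom ns>1$. So the Beilinson helix is reduced and admits no move preserving the rank. By Theorem 6.3 (a) it is the only reduced helix of its orbit, and by (a) a constructible helix is determined by its classes.

(c) Each constructible bundle is the last member of a constructible collection. If the last members of two collections have equal slopes, then the braid relating the collections lies in $B_n$ by Proposition 4.1. Conversely, a braid in $B_n$ does not change the last member. $\square$

For $n=2$, part (b) is Markov's theorem, and the first assertion of (c) is due to Drézet and Le Potier [DLP].

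Following [DK1], denote by $C_l^{\mathrm{Aut}}(\mathcal T)$ the set of non-commutative curves of genus $l$ in $\mathcal T$ modulo $\mathbb C$-linear autoequivalences. For $\mathbb P^2$ these sets are finite [DK2]. In higher dimension Theorem 6.3 (c) still gives finitely many constructible helices with bounded ranks, but the finiteness for curves is lost.

**Corollary 8.2.** *Let $n\ge3$, and let $(E_1,\dots,E_N)$ be a constructible collection with $\hom(E_1,E_2)=l+1$. Then $C_l^{\mathrm{Aut}}(D^b(\mathbb P^n))$ is infinite.*

*Proof.* Let $e_i=[E_i]$ and $L=\langle e_1,e_2,e_3\rangle$. The $j$-th power of the full twist in $B_3$ produces a strong exceptional pair with classes $\kappa_L^je_1,\kappa_L^je_2$. It generates a non-commutative curve $\mathcal A_j$ of genus $l$. The helix of $L$ is convex, so the sublattices $K_0(\mathcal A_j)$ are pairwise distinct.

Up to shift, the exceptional objects of $\mathcal A_j$ are the terms of the helix of its generating pair (see [DK1]). Each of them lies in a constructible collection which ends with $E_N$. So their slopes lie in the open interval of length $n+1$ between the slopes of $E_N(-n-1)$ and $E_N$.

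An autoequivalence acts on $K_0(\mathbb P^n)$ as $\pm\otimes\mathcal O(m)$ for some $m$ [BO]. If it sends $\mathcal A_j$ to $\mathcal A_{j'}$, then $|m|\le n$. Hence each orbit contains at most $2n+1$ of the curves $\mathcal A_j$. $\square$

We end with the question left open by Theorem 1.1. A positive answer would disprove the categorical conjecture for $\mathbb P^n$.

**Question 8.3.** Let $n\geq4$. Is there a full exceptional collection in $D^b(\mathbb P^n)$ whose classes generate a convex helix which is reduced for the rank and has a term of rank greater than one?
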